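\documentclass[reqno,12pt]{amsart}

\usepackage{enumerate}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{a4}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}
\newcommand\vol{\mathrm{vol}}
\newcommand\reg{\textnormal{reg}}
\newcommand\jz{\langle z\rangle}
\newcommand\bD{\mathbf D}
\newcommand\bW{\mathbf W}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}[section]
  \newtheorem{corollary}[theorem]{Corollary}
  \newtheorem{lemma}[theorem]{Lemma}
  \newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
  \newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Euler flows concentrated in codimension two]{Smooth Euler flows concentrated on\\ submanifolds of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

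\begin{abstract}
We construct smooth finite energy solutions of the incompressible Euler equation on $\R^n$, $n\geq3$, whose vorticity stays within distance $O(\eps)$ of a moving closed submanifold of codimension two, while that submanifold travels a distance independent of $\eps$.
No symmetry is assumed. In $\R^3$ one may start from any analytic knot or link.
The momenta of these flows converge to a path of augmented submanifolds in the sense of Haller and Vizman, with prescribed analytic initial point, and we determine its equations of motion.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Marsden and Weinstein \cite{MW83}, singular vortices in an ideal fluid have been viewed as points on coadjoint orbits of the volume preserving diffeomorphism group.
Two families of orbits are attached to closed submanifolds $N$ of codimension two.
The classical one consists of vortex filaments and membranes \cite{MW83,HV04,K12}.
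The second was found by Haller and Vizman \cite{HV24}, by reduction in a dual pair, and consists of submanifolds augmented by a momentum density $\gamma$.
They suggest these orbits as phase spaces for singular fluid motion.

The kinetic energy is infinite on both families, so the Euler equation does not define a motion there.
One has to thicken $N$ to a tube of radius $\eps$ and let $\eps$ tend to zero.
This raises two questions, cf.~\cite{JS17}.
Does the vorticity remain concentrated while the tube moves and changes its shape?
If it does, what is the law of motion?

For smooth Euler flows the first question has, to our knowledge, only been answered in the presence of a continuous symmetry, as for rings \cite{F70,BCM00} and helices \cite{DPMW22}.
For general curves, Jerrard and Seis \cite{JS17} derive the binormal flow under the hypothesis that concentration persists.
Recent constructions for other equations include the Gross--Pitaevskii filaments of \cite{PJMW26} and the viscous filaments of \cite{FIV26}.
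The closest result for the Euler equation concerns codimension one: Enciso, Fern\'andez and Meyer \cite{EFM26} show that analytic vortex sheets in $\R^3$ are limits of thin vortex layers on a fixed time interval.

We answer both questions for the augmented submanifolds of \cite{HV24} in codimension two, in every Euclidean space $\R^n$ with $n\geq3$.
The precise statement is Theorem~\ref{T:main}. Here is an outline.

Let $(N,\gamma)$ be analytic, and suppose $\gamma$ is nowhere tangent to $N$.
We construct smooth solutions $u_\eps$ of the unforced Euler equation, on a time interval independent of $\eps$, with vorticity supported within distance $O(\eps)$ of a submanifold $N_t$ whose normal velocity is nowhere zero.
In each normal plane the flow looks like a travelling pair of opposite vortices, which perform about $1/\eps$ revolutions during this time.
The rescaled momenta $\eps^{-2}u_\eps$ converge to a path $(N_t,\gamma_t)$ starting at $(N,\gamma)$.
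A vortex membrane of any strength may be added to the limit, so that both families of orbits appear.
The motion is governed by a closed system which couples $(N_t,\gamma_t)$ to compressible flows along $N_t$, one for each streamline in the two cores.
Models of this kind for curves go back to Crow \cite{C70}, Moore and Saffman \cite{MS72}, Zakharov \cite{Z88}, and Lundgren and Ashurst \cite{LA89}, who obtained them by formal asymptotics.

The theorem is local in time and requires analytic data.
It does not settle the vortex filament conjecture \cite{JS17,DPMW22}, which concerns a single vortex and about $\eps^{-2}/|\log\eps|$ revolutions.
In our regime the circulations of the two cores cancel to leading order.

In the proof the flow in each core is written as the image of a rotation invariant flow under a time dependent embedding, an idea familiar from \cite{Kr62,AM78}.
The conserved quantities of the planar Euler equation serve as slow variables.
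They are propagated by the Cauchy--Kovalevskaya method, in majorant norms similar to those of \cite{W79}, and the other variables are found by inverting the steady planar equation.
As in Neishtadt's averaging theorem \cite{N84}, about $1/\eps$ iterations leave an error $e^{-c/\eps}$.
For a short time this beats every instability of the flow, so no stability theory is needed.

Section~\ref{S:result} introduces the limit equations and states the theorem.
The planar problem is treated in Section~\ref{S:planar}, and the Biot--Savart law on thin tubes in Section~\ref{S:BS}.
We construct the solutions in Section~\ref{S:construction} and pass to the limit in Section~\ref{S:limit}.

\section{Vortex pairs along submanifolds}\label{S:result}

Throughout, $n\geq3$, $k=n-2$, $\mu$ is the Euclidean volume form on $\R^n$, and $S$ is a closed oriented real analytic manifold of dimension $k$, not necessarily connected.

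\subsection{Moment maps}

Let $\varphi\colon S\to\R^n$ be an embedding with image $N$ and induced volume form $\vol$.
We orient the normal planes so that $\mu=dx_1\wedge dx_2\wedge\vol$ along $N$, and write $x^\perp=(-x_2,x_1)$.
An augmentation of $N$ is a density on $N$ with values in $T^*\R^n$.
It has the form
\begin{equation}\label{E:gamma}
\gamma=(p+m)^\flat\otimes\vol
\end{equation}
with a normal vector field $p$ and a tangent vector field $m$.

If $X$ belongs to the Lie algebra $\mathfrak X_c(\R^n,\mu)$ of compactly supported divergence free vector fields, then $i_X\mu=dA$ for a compactly supported $k$-form $A$.
For $\kappa\in\R$ we put
\begin{equation}\label{E:J}
\langle J_\kappa(N,\gamma),X\rangle=\int_N\gamma(X)+\kappa\int_NA.
\end{equation}
The second term is the moment map for vortex membranes of strength $\kappa$, see \cite{HV04}.
The first is the moment map of \cite{HV24}.
It identifies the components of $T^*_{\reg,\times}\Gr_S(\R^n)$, where $m=0$ and $p$ is nowhere zero, with coadjoint orbits. For curves, it also yields orbits with $m$ nowhere zero, see \cite[Corollaries~3.4 and~3.5]{HV24}.

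\subsection{Travelling pairs}

Let $D\subseteq\R^2$ be the closed disc of radius $2$, with coordinate $y$, and put $r=|y|$ and $\partial_\theta=y^\perp\cdot\partial_y$.
Fix a smooth radial function $\omega_*\geq0$ supported in $\{r\leq1\}$ with $\omega_*(0)>0$, and put $\Gamma=\int\omega_*\,dy$.
Let $F$ be a Euclidean vector space.

A \emph{travelling pair} in an oriented Euclidean plane consists of two orientation preserving embeddings $Z_\pm$ of $D$ with disjoint images, a vector $V$ in the plane, radial functions $\Omega_\pm$, and $F$-valued radial functions $w_\pm$ vanishing for $r\geq1$, subject to
\begin{equation}\label{E:pair}
v\circ Z_\pm=V+\Omega_\pm\partial_\theta Z_\pm.
\end{equation}
Here $v$ is the decaying divergence free vector field on the plane with vorticity $\sum_\pm\pm(Z_\pm)_*(\omega_*\,dy)$.
Thus $v$ is a planar Euler flow which translates with velocity $V$, and $Z_\pm$ maps circles to streamlines of $v-V$.
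The axial velocity $w=\sum_\pm w_\pm\circ Z_\pm^{-1}$, extended by zero, is constant along these streamlines.

The impulse, the axial flux and the energy of the pair are
\[
p=-\int x^\perp\curl v\,dx,\qquad m=\int w\,dx,\qquad E=\frac12\int|v|^2dx.
\]
The energy is finite since the total circulation vanishes.
Writing $\av$ for the average over circles about the origin, we also need the area density and the Bernoulli function of the streamlines,
\[
a_\pm(r)=\av\det\partial_yZ_\pm,\qquad b_\pm(r)=\mp\int_r^1\Omega_\pm\omega_*\,r\,dr.
\]

\subsection{The limit equations}

Consider embeddings $\varphi(t)\colon S\to\R^n$ with images $N_t$.
Suppose we are given, for each $(t,s)$, a travelling pair in the normal plane at $\varphi(t,s)$, with $F$ the tangent space at that point.
This determines an augmentation $\gamma_t$ by \eqref{E:gamma}.
For fixed $r$ we regard $w_\pm$ as a vector field on $S$, with dual 1-form $w_\pm^\flat$ for the induced metric.
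The limit equations are
\begin{gather}
\partial_t\varphi=V,\label{E:L1}\\
\partial_t(a_\pm\vol)+L_{w_\pm}(a_\pm\vol)=0,\label{E:L2}\\
\partial_tw_\pm^\flat+i_{w_\pm}dw_\pm^\flat+d\bigl(b_\pm+\tfrac12|w_\pm|^2\bigr)=0,\label{E:L3}\\
\partial_t\bigl((p+m)\vol\bigr)-\kappa V^\perp\vol=(\dv_N\Theta)\vol.\label{E:L4}
\end{gather}
With $\pi_N$ the orthogonal projection onto $TN_t$, the stress tensor is
\[
\Theta=\bigl(E-\tfrac12p\cdot V\bigr)\pi_N-\int w\otimes w\,dx-V\otimes m.
\]
Its rows are tangent vector fields on $N_t$, and $\dv_N$ is applied to each row.

\begin{theorem}\label{T:main}
Let $\varphi^0\colon S\to\R^n$ be an analytic embedding, let $\gamma^0$ be an analytic augmentation whose normal part $p^0$ is nowhere zero, and let $\kappa\in\R$.
After multiplying $\omega_*$ by a sufficiently small positive constant, there exist $T_0,C>0$ and a solution of \eqref{E:L1}--\eqref{E:L4} for $|t|\leq T_0$, analytic in $(t,s)$, with $\varphi(0)=\varphi^0$, $\gamma_0=\gamma^0$ and $V$ nowhere zero, which has the following property.

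For every sufficiently small $\eps>0$ there is a smooth finite energy solution of
\[
\partial_tu_\eps+u_\eps\cdot\nabla u_\eps+\nabla\mathsf p_\eps=0,\qquad\dv u_\eps=0
\]
on $[-T_0,T_0]\times\R^n$ such that, for all $|t|\leq T_0$:
\begin{enumerate}[(a)]
\item The vorticity $du_\eps^\flat(t)$ is supported within distance $C\eps$ of $N_t$.
\item As $\eps\to0$, the velocity $u_\eps(t,\varphi(t,s)+\eps x)$ converges to $v(x)+w(x)$, locally uniformly for $x$ in the normal plane at $\varphi(t,s)$.
\item For all $X\in\mathfrak X_c(\R^n,\mu)$,
\[
\lim_{\eps\to0}\eps^{-2}\int_{\R^n}u_\eps(t)\cdot X\,\mu=\langle J_\kappa(N_t,\gamma_t),X\rangle.
\]
\end{enumerate}
\end{theorem}

The symmetry $u(t,x)\mapsto cu(ct,x)$ multiplies $\omega_*$, $\gamma^0$ and $\kappa$ by $c$.
In the proof we may therefore keep $\omega_*$ fixed and assume that $\min|p^0|$ is large.

\section{The planar problem}\label{S:planar}

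Travelling pairs are classical, see for instance \cite{No75}.
We need to know that widely separated pairs are nondegenerate, once the conserved quantities are fixed.
We write $H^j$ for the Sobolev spaces on $D$, and fix $J=n+5$.

\subsection{Configurations}

A \emph{configuration} is a tuple
\[
Y=(q,V,\eta_\pm,\zeta_\pm,\Omega_\pm,W_\pm,w_\pm)
\]
of the following kind.
The vectors $q$ and $V$ lie in $\R^2$.
The maps $\eta_\pm\colon D\to\R^2$ and $\zeta_\pm\colon D\to F$ belong to $H^J$, together with their derivatives along $\partial_\theta$, and satisfy
\[
\av(y^\perp\cdot\eta_\pm)=0,\qquad\int\omega_*\eta_\pm\,dy=0,\qquad\av\zeta_\pm=0.
\]
The functions $\Omega_\pm$ are radial with $\Omega_\pm y^\perp\in H^J$.
Finally, $W_\pm,w_\pm\in H^J$ are radial and $F$-valued, and $w_\pm=0$ for $r\geq1$.
Configurations form a Hilbert space.
We only consider those with $\eta_\pm$ small and $|q|$ large, and put
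\[
Z_\pm=\pm q+y+\eta_\pm,\qquad\Xi_\pm=(Z_\pm,\zeta_\pm).
\]

Push the 2-forms $\pm\omega_*\,dy+d(w_\pm\cdot dz)$ on $D\times F$ forward to $\R^2\oplus F$ by the maps $(y,z)\mapsto\Xi_\pm(y)+z$.
Their sum is the vorticity of the vector field $v+w$, which we call the \emph{planar flow} of $Y$.
Here $w=\sum w_\pm\circ Z_\pm^{-1}$, and $v$ is the decaying divergence free field on $\R^2$ with vorticity $\sum(Z_\pm)_*(\varpi_\pm dy)$, where
\[
\varpi_\pm\,dy=\pm\omega_*\,dy-d(w_\pm\cdot d\zeta_\pm).
\]
We define the defect $\mathcal G=(\mathcal G_+,\mathcal G_-)$ and the slow variables $\mathcal C$ by
\begin{align*}
\mathcal G_\pm(Y)&=\bigl(V+\Omega_\pm\partial_\theta Z_\pm-v\circ Z_\pm,\ W_\pm+\Omega_\pm\partial_\theta\zeta_\pm-w_\pm\bigr),\\
\mathcal C(Y)&=(P,a_\pm,w_\pm),\qquad P=\sum_\pm\int\varpi_\pm Z_\pm\,dy,\quad a_\pm=\av\det\partial_yZ_\pm.
\end{align*}
The $a_\pm$ are radial functions in $H^{J-1}$.
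Note that $\mathcal C$ depends only on $\Xi$ and $w$.
If $\mathcal G(Y)=0$ and $\Omega_\pm$ has no zeros, then $\zeta_\pm=0$ and $W_\pm=w_\pm$, so $Y$ is a travelling pair with impulse $p=-P^\perp$.

On pairs $g_\pm=(g_\pm',g_\pm'')\in H^J(D,\R^2\oplus F)$ we let $\Pi$ be the projection onto
\[
\Bigl\{g:\av(y\cdot g'_\pm)=0,\ \int\omega_*g_+'\,dy=\int\omega_*g_-'\,dy\Bigr\}
\]
whose kernel consists of the pairs $g_\pm=(\chi_\pm\pm c,0)$, with $c\in\R^2$ and $\chi_\pm$ an $O(2)$ equivariant vector field.
Averaging over $O(2)$ shows that $\Pi$ is bounded.

\begin{lemma}\label{L:planar}
The maps $\mathcal G$, with values in $H^J$, and $\mathcal C$ are analytic.
Moreover,
\begin{equation}\label{E:conserved}
D_\Xi\mathcal C(Y)[\mathcal G(Y)]=0,
\end{equation}
and, locally uniformly in $Y$,
\begin{equation}\label{E:inj}
\|g\|_{H^J}\leq C\bigl(\|\Pi g\|_{H^J}+\|D_\Xi\mathcal C(Y)[g]\|\bigr).
\end{equation}
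\end{lemma}

\begin{proof}
We have $\Omega(y)=\int_0^1\alpha\curl(\Omega y^\perp)(\alpha y)\,d\alpha\in H^{J-1}$, and hence $y_i\partial_y\Omega\in H^{J-1}$.
The formula $\partial_y(\Omega\partial_\theta f)=\Omega\,\partial_y\partial_\theta f+(y^\perp\cdot\partial_yf)\partial_y\Omega$ then shows that $\Omega\partial_\theta\eta$ and $\Omega\partial_\theta\zeta$ are bounded bilinear expressions with values in $H^J$.

On the annulus $3/2\leq r\leq2$ the function $v\circ Z_\pm$ is given by a Biot--Savart integral without singularity, which is analytic in $Y$ with values in $H^J$.
On $D$ it solves the equation $\Delta v=\nabla^\perp\curl v$, pulled back by $Z_\pm$.
The right hand side is analytic in $Y$ with values in $H^{J-2}$.
The pulled back Laplacian $H^J\to H^{J-2}$ is analytic in $\eta_\pm$ and close to the flat one, so its Dirichlet problem is invertible.
Thus $\mathcal G$ is analytic. The map $\mathcal C$ is polynomial.

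The integral of $D_\Xi a_\pm[g]$ over a disc about the origin is the flux of $g_\pm'$ through the image of its boundary under $Z_\pm$.
This flux vanishes for $V$, for the tangent field $\Omega_\pm\partial_\theta Z_\pm$, and for $v\circ Z_\pm$.
Next,
\[
D_\Xi P[g]=\sum_\pm\int\varpi_\pm g_\pm'\,dy-Z_\pm\,d(w_\pm\cdot dg_\pm'').
\]
For $g=\Omega\partial_\theta\Xi$ the integrand is $\Omega\partial_\theta(\varpi Z)\,dy$, whose integral is zero.
Radial functions $g''_\pm$ do not contribute.
The constant $V$ does not contribute because the total circulation is zero, and $v\circ Z_\pm$ does not because $\int v\curl v\,dx=0$.
This proves \eqref{E:conserved}.

It suffices to check \eqref{E:inj} on the kernel of $\Pi$.
There $D_\Xi a_\pm[g]$ is independent of $c$ and is a small perturbation of $\dv\chi_\pm$.
The divergence is an isomorphism from $O(2)$ equivariant fields in $H^J$ onto radial functions in $H^{J-1}$. Its inverse is the gradient of the solution of the Dirichlet problem.
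This controls $\chi_\pm$.
The constant $c$ contributes $2\Gamma c$ to $D_\Xi P[g]$, so it is controlled too.
\end{proof}

\subsection{Nondegeneracy}

Let $\mathcal K=\nabla^\perp\Delta^{-1}$ be the planar Biot--Savart operator and write $v_0=\mathcal K\omega_*=\Omega_0y^\perp$.
The function $\Omega_0$ is smooth and positive.
The linearization of \eqref{E:pair} at a single circular vortex is
\[
\mathcal L\eta=[v_0,\eta]+\mathcal K\dv(\omega_*\eta).
\]
It commutes with rotations.
Let $\mathcal H$ be the space of vector fields in $H^J$ whose average under the action of $SO(2)$ is zero. This space contains the constant fields.

\begin{lemma}\label{L:single}
The operator $\mathcal L\colon\{\eta\in\mathcal H:\partial_\theta\eta\in H^J\}\to\mathcal H$ has the constant fields as its kernel, and its range is $\{g\in\mathcal H:\int\omega_*g\,dy=0\}$.
\end{lemma}

\begin{proof}
We have $[v_0,\eta]=\Omega_0(\partial_\theta\eta-\eta^\perp)-(\eta\cdot\partial_y\Omega_0)y^\perp$.
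The operator $\eta\mapsto\partial_\theta\eta-\eta^\perp$ generates the $SO(2)$ action, so the first summand is invertible on $\mathcal H$.
The second commutes with the first and has square zero.
Hence $\eta\mapsto[v_0,\eta]$ is invertible, and its compact perturbation $\tilde{\mathcal L}\eta=[v_0,\eta]+\mathcal K(\eta\cdot\partial_y\omega_*)$ is Fredholm of index zero.
Since $\dv\tilde{\mathcal L}\eta=\Omega_0\partial_\theta\dv\eta$, we have
\[
\mathcal L=(1+Q)\tilde{\mathcal L},\qquad Qg=\mathcal K\bigl(\omega_*(\Omega_0\partial_\theta)^{-1}\dv g\bigr).
\]
The operator $Q$ is bounded on $\mathcal H$ and $Q^2=0$.
So $\mathcal L$ is Fredholm of index zero.

Suppose $\mathcal L\eta=0$.
Taking the divergence gives $\dv\eta=0$.
Let $\psi$ be the decaying solution of $\Delta\psi=\eta_r\omega_*'$ on $\R^2$, and put $h=r\Omega_0>0$.
The radial component of $\mathcal L\eta=0$ gives $\psi=h\eta_r$ on $D$.
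We have $h''+h'/r-h/r^2=\omega_*'$.
Therefore the angular Fourier coefficients $f_j$, $j\neq0$, of $\psi/h$ satisfy
\[
(rh^2f_j')'=(j^2-1)h^2f_j/r.
\]
Multiply by $\bar f_j$ and integrate over $(0,\infty)$.
There is no boundary term at $0$, by regularity. There is none at $\infty$, where $h$ is a multiple of $r^{-1}$ and $f_j$ is a multiple of $r^{1-|j|}$.
We find that $f_{\pm1}$ are constant and all other $f_j$ vanish.
Together with $\dv\eta=0$ this shows that $\eta$ is constant.
Conversely, constant fields lie in the kernel, by translation invariance.

The range thus has codimension two.
For a single core, $\int\omega_*(\Omega_0\partial_\theta Z-v\circ Z)\,dy=0$ for all $Z$.
Differentiating gives $\int\omega_*\mathcal L\eta\,dy=0$, which identifies the range.
\end{proof}

\begin{proposition}\label{P:pairs}
For sufficiently large $|P|$ and arbitrary $w_\pm$ there is a travelling pair $Y$ with $\mathcal C(Y)=(P,1,w_\pm)$, depending analytically on $(P,w_\pm)$.
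It satisfies $\eta_\pm=O(|P|^{-1})$, $\Omega_\pm=\pm\Omega_0+O(|P|^{-1})$, and
\begin{equation}\label{E:V}
V=\frac{\Gamma^2}{2\pi}\frac p{|p|^2}+O(|p|^{-2}).
\end{equation}
The map $\Phi=(\mathcal C,\Pi\mathcal G)$ has an analytic local inverse at $Y$.
\end{proposition}

\begin{proof}
Put $\zeta_\pm=0$ and $W_\pm=w_\pm$.
Then the axial part of $\mathcal G$ vanishes, the planar part does not involve $w_\pm$, and $P=2\Gamma q$.
For fixed $q$ consider the map $(V,\eta_\pm,\Omega_\pm)\mapsto(a_\pm,\Pi\mathcal G)$.
The velocity which each core induces on the other is $O(|q|^{-1})$ in $H^J$, uniformly on a fixed complex ball of $\eta_\pm$.
If this interaction is dropped, the map is independent of $q$ and takes $(0,0,\pm\Omega_0)$ to $(1,0)$. Its derivative there is
\[
(V,\eta_\pm,\Omega_\pm)\mapsto\bigl(\av\dv\eta_\pm,\ \Pi(V+\Omega_\pm y^\perp\pm\mathcal L\eta_\pm)\bigr).
\]
This is an isomorphism.
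Indeed, the first component determines the equivariant part of $\eta_\pm$.
The common $\omega_*$-mean of the second component determines $V$.
Lemma~\ref{L:single} then determines the part of $\eta_\pm$ in $\mathcal H$, and the azimuthal average determines $\Omega_\pm$.

For large $|q|$ the implicit function theorem now gives a solution of $a_\pm=1$, $\Pi\mathcal G=0$, at distance $O(|q|^{-1})$, at which the derivative is still invertible.
By \eqref{E:conserved} and \eqref{E:inj} it satisfies $\mathcal G=0$.
Integrating \eqref{E:pair} against $\omega_*$, the self-induced velocity drops out and we obtain \eqref{E:V}.

Finally, $D\Phi(Y)$ is triangular with invertible diagonal blocks.
The variation $\delta w$ is a component of $D\Phi$.
The axial part $\delta W+\Omega\partial_\theta\delta\zeta-\delta w$ of $D\mathcal G$ determines $\delta W$ and $\delta\zeta$.
Then $\delta P$ determines $\delta q$, and the remaining block was treated above.
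\end{proof}

\section{The Biot--Savart law on thin tubes}\label{S:BS}

From now on we identify $S$ with $\varphi^0(S)\subseteq\R^n$, and denote its volume element by $ds$.
Let $\nabla_1,\dotsc,\nabla_n$ be the analytic vector fields on $S$ obtained by projecting the standard basis of $\R^n$. In this and the next section $\nabla$ stands for this tuple, unless it is applied to a function on $\R^n$.

\subsection{Majorant norms}

Let $0<\sigma,T\leq1$ and $\rho(t)=\sigma(2-|t|/T)$.
For a function $f$ on $[-T,T]\times S$ with values in a complex Banach space, let $|f|_{l,j}(t)$ be the maximum of $\|\partial_t^l\nabla_{i_1}\cdots\nabla_{i_j}f(t,s)\|$ over all $s$ and all words $i_1,\dotsc,i_j$.
The norm of level $\nu\in\mathbb N$ is
\begin{equation}\label{E:norm}
\|f\|_\nu=\sum_{l+j\leq\nu}c_{l,j}(f),\qquad
c_{l,j}(f)=\frac{(T/\sigma)^l}{(l+j)!}\sup_{|t|\leq T}\rho(t)^{l+j}|f|_{l,j}(t).
\end{equation}

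\begin{lemma}\label{L:norm}
\begin{enumerate}[(a)]
\item $\|fg\|_\nu\leq\|f\|_\nu\|g\|_\nu$ for every bilinear product of norm one.
\item $\|\nabla f\|_{\nu-1}\leq(\nu/\sigma)\|f\|_\nu$ and $\|\partial_tf\|_{\nu-1}\leq(\nu/T)\|f\|_\nu$.
\item If $g=\int_0^tf\,dt$, then $\|g\|_\nu\leq3T\|f\|_\nu$ and $\|\nabla g\|_{\nu-1}\leq3(T/\sigma)\|f\|_\nu$.
\item Let $\chi$ be holomorphic and bounded by $C_0$ on the balls of radius $r_0$ about the values of $f$.
If $\|f\|_\nu-c_{0,0}(f)\leq r_0/6$, then $\|\chi\circ f\|_\nu\leq2C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the Leibniz rule and $\binom l{l'}\binom j{j'}\leq\binom{l+j}{l'+j'}$.
Part (b) follows from $\rho\geq\sigma$.

For (c) and $l\geq1$ we have $c_{l,j}(g)\leq2Tc_{l-1,j}(f)$ and $c_{l,j}(\nabla g)=(T/\sigma)c_{l-1,j+1}(f)$.
Since $\rho$ decreases with $|t|$, we have $c_{0,j}(g)\leq Tc_{0,j}(f)$.
The inequality $(j+1)\int_0^{|t|}\rho^{-j-1}\leq2(T/\sigma)\rho(t)^{-j}$ gives $c_{0,j}(\nabla g)\leq2(T/\sigma)c_{0,j+1}(f)$.

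For (d), compute the derivatives of $\chi\circ f$ at a point from the Taylor series of $\chi$ at the value of $f$.
Its $i$-th multilinear coefficient has norm at most $C_0(e/r_0)^i$, and each of the $i$ arguments receives at least one derivative.
As in (a) we get $\|\chi\circ f\|_\nu\leq C_0\sum_i(e/6)^i$.
\end{proof}

A fixed analytic function on $S$ satisfies $\|f\|_\nu-c_{0,0}(f)\leq C\sigma$ for small $\sigma$, uniformly in $\nu$ and $T$.
Treating $s$ as one of the arguments in (d), we obtain the following rule, which we use without further mention.
If $\chi(s,\cdot)$ is analytic near the graph of an analytic function $f^0$, and $\sigma$ is small, then $f\mapsto\chi(s,f)$ is bounded and holomorphic on a ball about $f^0$. The radius and the bound are independent of $\nu$ and $T$.
By the chain rule the same holds for the norm $\|f\|_\nu+\|\nabla f\|_\nu$.

We write $f=O(\alpha)$ if $\|f\|_\nu\leq C\alpha$ with $C$ independent of $\nu$, $T$ and $\eps$.
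Each use of (b) or (c) lowers the level by one, which we suppress in this notation.

For functions of two points $s,s'\in S$ we put $z=(s'-s)/\eps$ and $\jz=1+|z|$.
We write $f=O(\alpha\jz^i)$ if the following variant of \eqref{E:norm} is at most $C\alpha$: each $\nabla_j$ is replaced by the diagonal field $\nabla_j+\nabla_j'$, and the weight $\jz^{-i}$ is inserted in the supremum over $(s,s')$.
Such a bound can be checked separately on finitely many regions in $S\times S$.
The proofs of (a) and (d) carry over, with exponents adding under products.

\begin{lemma}\label{L:two}
For small $\sigma$ the following hold.
\begin{enumerate}[(a)]
\item If $f$ and $\nabla f$ are $O(1)$, then $f(s')-f(s)=O(\eps\jz)$.
\item If also $\nabla^2f=O(1)$, then $f(s')-f(s)-(s'-s)\cdot\nabla f(s)=O(\eps^2\jz^2)$.
\item If $f(s,s')=O(\jz^{1-n})$, then $\eps^{-k}\int_Sf(s,s')\,ds'=O(1)$.
\end{enumerate}
\end{lemma}

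\begin{proof}
For (a), apply the mean value theorem to each derivative of $f$.

For (b), write $(s'-s)\cdot\nabla f(s)=\xi f$, where $\xi$ is an analytic vector field on $S\times S$ tangent to the first factor.
In a chart, $\xi=(\alpha'-\alpha)\cdot\partial_\alpha$ up to second order on the diagonal.
Hence its bracket with a diagonal field is tangent to the first factor and vanishes to second order on the diagonal, and the same is true of iterated brackets.
By analyticity a $j$-fold bracket is bounded by $C^jj!\,|s-s'|^2$.
Now apply a word in the diagonal fields to the expression in (b).
We obtain the same expression for the corresponding derivative of $f$, which is estimated by Taylor's formula, and Leibniz terms containing an iterated bracket, which are summed as in Lemma~\ref{L:norm}(a).

For (c), Stokes' theorem shows that $\nabla_j\int f\,ds'$ is the integral of the Lie derivative of $f\,ds'$ along $\nabla_j+\nabla_j'$.
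The iterated Lie derivatives of $ds'$ obey analytic bounds, and $\eps^{-k}\int\jz^{1-n}ds'\leq C$ because $n-1>k$.
\end{proof}

\subsection{The tubes}

We apply Section~\ref{S:planar} with $F=\R^n$, and only use configurations whose axial parts at $s$ lie in $T_sS$.
By $O(F)$ equivariance this condition is preserved by $\Phi$ and by its local inverse.
Choose a smooth radial function $w_*$ supported in $\{r\leq1\}$ with $\int w_*\,dy=1$.
Let $Y^0(s)$ be the pair of Proposition~\ref{P:pairs} with
\[
P=(0,|p^0(s)|),\qquad w_+=m^0(s)w_*,\qquad w_-=0,
\]
where $m^0$ is the tangent part of $\gamma^0$.
Identify $\R^2$ with the normal plane by means of the frame $\mathbf e_1=p^0/|p^0|$, $\mathbf e_2=\mathbf e_1^\perp$.
Then $Y^0$ has impulse $p^0$ and axial flux $m^0$.

A pair $(\varphi,Y)$ of complex valued functions on $[-T,T]\times S$ is called \emph{admissible} of level $\nu$ if
\[
\|\nabla^j(\varphi-\varphi^0)\|_\nu<\delta\quad(j=0,1,2),\qquad\|\nabla^j(Y-Y^0)\|_\nu<\delta\quad(j=0,1).
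\]
The numbers $\sigma$ and $\delta$ are small and depend only on the data. Constants may depend on them.
We always assume $\eps\nu\leq1$.
Geometric formulas are written for real $(\varphi,Y)$ and extended holomorphically.

Consider the linear map $\R^2\oplus T_sS\to\R^n$ which is $d\varphi$ on $T_sS$ and takes the basis of $\R^2$ to the components of $\mathbf e_1,\mathbf e_2$ normal to $\varphi$.
Let $e$ be the isometry in its polar decomposition, and put $G=e^{-1}d\varphi\colon T_sS\to T_sS$.
Both are analytic functions of $s$ and $\nabla\varphi$.

We measure lengths in units of $\eps$, and define two tubes and their vorticity by
\begin{equation}\label{E:tubes}
\Psi_\pm=\varphi/\eps+e\,\Xi_\pm\colon D\times S\to\R^n,\qquad
\omega=\sum_\pm(\Psi_\pm)_*\bigl(\omega_\pm\,dy+\eps^{-1}d\lambda_\pm\bigr).
\end{equation}
Here $\omega_+=(1+\eps\kappa/\Gamma)\omega_*$ and $\omega_-=-\omega_*$, and $\lambda_\pm$ is the $r$-dependent 1-form $w_\pm\cdot G(\,\cdot\,)$ on $S$.
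For real $(\varphi,Y)$ and small $\eps$ the $\Psi_\pm$ are embeddings with disjoint images, and $\omega$ is a closed 2-form with compact support.
The decaying divergence free field $U$ with $dU^\flat=\omega$ satisfies
\begin{equation}\label{E:BS}
\Delta U_j=\sum_i\partial_i\omega_{ij},\qquad U_j=\sum_iK_i*\omega_{ij},\qquad K(x)=\frac x{|S^{n-1}||x|^n}.
\end{equation}

We often drop the index $\pm$.
The Euclidean gradient pulls back under $\Psi$ to an operator $\bD=\mathsf A\,(\partial_y,\eps\nabla)$, with a matrix $\mathsf A$.
Write $\Psi^*\mu=\eps^{-k}\mathsf j\,dy\,ds$, and regard $\omega\circ\Psi$ and $M=\mathsf j\,\omega\circ\Psi$ as matrices.
The quantities $\mathsf A$, $\omega\circ\Psi$ and $M$ are analytic functions of $s$, $\nabla\varphi$, $Y$, and of $\eps\nabla(e\Xi)$, $\eps\nabla\lambda$, $\eps\kappa$, with values in $H^{J-1}$.
A superscript $0$ on one of them means that the last three arguments are set to zero.
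This changes it by $O(\eps)$, and yields the corresponding quantity for the planar flow of $Y(s)$, placed in $\R^n$ by $e$.

Accordingly we put $\bD^0=\mathsf A^0(\partial_y,0)$ and $u^0=e\,(v\circ Z,w)$.
The planar quantities $\mathsf A^0$, $(\omega\circ\Psi)^0$, $M^0$ and $u^0$ are $O(1)$ together with their first derivatives $\nabla$. For $u^0$ this holds with values in $H^J$.
The vorticity of a planar flow has integral zero over the plane, so
\begin{equation}\label{E:zero}
\sum_\pm\int M_\pm^0\,dy=0,\qquad\sum_\pm\int M_\pm\,dy=O(\eps).
\end{equation}

\subsection{The induced velocity}

On the annulus $3/2\leq r\leq2$, the velocity $U\circ\Psi$ is given by the nonsingular integral
\[
g(y,s)=\eps^{-k}\int_S\sum_\pm\int_{|y'|\leq1}K\bigl(\Psi(y,s)-\Psi_\pm(y',s')\bigr)\cdot M_\pm(y',s')\,dy'\,ds'.
\]
For a single tube the error in the next lemma would be $\eps|\log\eps|$.
It is \eqref{E:zero} that removes the logarithm.

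\begin{lemma}\label{L:boundary}
For admissible $(\varphi,Y)$ we have $g=u^0+O(\eps)$, with values in $H^J$ of the annulus.
\end{lemma}

\begin{proof}
We first freeze the unknowns at the point $s$.
The argument of $K$ is $d-c$, where
\[
d=(e\Xi)(y,s)-(e\Xi_\pm)(y',s'),\qquad c=\bigl(\varphi(s')-\varphi(s)\bigr)/\eps.
\]
Let $d^0$ be the value of $d$ at $s'=s$. Put $c^0=z+z\cdot\nabla(\varphi-\varphi^0)(s)$ and
\[
\mathcal F(z)=\sum_\pm\int K(d^0-c^0)\cdot M^0_\pm(y',s)\,dy'.
\]
By Lemma~\ref{L:two}, uniformly in $y'$,
\begin{equation}\label{E:freeze}
d-d^0=O(\eps\jz),\quad c-c^0=O(\eps\jz^2),\quad M(s')-M^0(s)=O(\eps\jz).
\end{equation}

Fix $z_0$ large compared with $\sup|d|$.
Both $c$ and $c^0$ differ from $z$ by at most $C\delta|z|$.
For $|z|\leq z_0$, the segment from $d-c$ to $d^0-c^0$ therefore stays close to a real vector whose normal component has length at least $1/4$, because $|y|\geq3/2$ and $|y'|\leq1$.
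For $|z|\geq z_0$ and $0\leq\alpha\leq1$, the segment from $\alpha d-c$ to $\alpha d^0-c^0$ stays within a small multiple of $|z|$ from $-z$.
In both cases the terms with $l+j\geq1$ in the norm of these arguments add up to at most $C(\sigma+\delta)\jz$.
By homogeneity and Lemma~\ref{L:norm}(d), we have $D^iK=O(\jz^{1-n-i})$ along these segments, for $i\leq2$.

For $|z|\leq z_0$ it follows from \eqref{E:freeze} that the integrand of $g$ with respect to $s'$ differs from $\mathcal F(z)$ by $O(\eps)$.
For $|z|\geq z_0$ we write
\begin{equation}\label{E:dipole}
K(d-c)=K(-c)+\int_0^1DK(\alpha d-c)[d]\,d\alpha,
\end{equation}
and likewise for $K(d^0-c^0)$.
By \eqref{E:zero} the first summand contributes $O(\eps\jz^{1-n})$ to the integrand of $g$, and nothing to $\mathcal F$.
By \eqref{E:freeze} the contributions of the second summands differ by $O(\eps\jz^{1-n})$.
Lemma~\ref{L:two}(c) gives
\[
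g=I_\eps+O(\eps),\qquad I_\eps=\eps^{-k}\int_S\mathcal F\bigl((s'-s)/\eps\bigr)\,ds'.
\]

The Biot--Savart law for the planar flow reads $u^0=\int_{T_sS}\mathcal F(z)\,dz$.
Both $I_\eps$ and $u^0$ depend only on $s$ and on the values $\nabla\varphi(s)$ and $Y(s)$.
By Lemma~\ref{L:norm}(d) it suffices to show that $I_\eps-u^0$ is holomorphic and bounded by $C\eps$ on a fixed complex neighborhood of the initial values of these arguments.

Let $\chi$ be an analytic chart of $S$, defined near a closed ball of small radius $3b$, and let $s=\chi(\alpha)$ with $|\alpha|<b$.
Let $\vartheta$ be a cutoff function supported inside this ball and equal to $1$ for $|\alpha'|\leq2b$.
For complex $\alpha$ with $|\operatorname{Im}\alpha|$ small compared with $b$, deform the domain of integration by $\alpha'\mapsto\alpha'+i\vartheta(\alpha')\operatorname{Im}\alpha$.
The arguments of $K$ stay in the regions described above, and by Cauchy's theorem we obtain a holomorphic extension of $I_\eps$.
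By \eqref{E:zero} and \eqref{E:dipole} we have $|\mathcal F|\leq C\jz^{-n}$ and $|D\mathcal F|\leq C\jz^{-n-1}$ there.

On the part of the contour where $\alpha'=\alpha+\eps x$ with $x$ real and $|\eps x|\leq b$, we have $|z-d\chi(\alpha)x|\leq C\eps|x|^2$, and the density of $ds'$ varies by at most $C\eps|x|$.
Replacing both by their values for the tangent space costs at most $C\eps\int_{\R^k}(1+|x|)^{1-n}dx$.
The remaining parts of $I_\eps$ and of $u^0$ are at most $C\eps^2$.
\end{proof}

Inside the tubes, \eqref{E:BS} says that $U\circ\Psi$ solves
\begin{equation}\label{E:Dirichlet}
\bD\cdot\bD\,\tilde u=\bD\cdot(\omega\circ\Psi)\quad\text{on }D\times S,\qquad\tilde u=g\quad\text{on }\partial D\times S.
\end{equation}
The operator $\Delta^0=\bD^0\cdot\bD^0$ is the planar Laplacian pulled back by $Z$.
For a function $u^1$ on $[-T,T]\times S$ with values in $H^J$ we define $\mathcal U=\mathcal U(\varphi,Y,u^1)$ by the planar Dirichlet problems
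\begin{align*}
\Delta^0\mathcal U&=\eps^{-1}\bD\cdot(\omega\circ\Psi-\bD u^0)-(\bD\cdot\bD-\Delta^0)u^1,\\
\mathcal U|_{\partial D}&=\eps^{-1}(g-u^0)|_{\partial D}.
\end{align*}
Then $u^0+\eps u^1$ solves \eqref{E:Dirichlet} if and only if $\mathcal U=u^1$.

\begin{proposition}\label{P:velocity}
The map $\mathcal U$ is holomorphic, and for admissible $(\varphi,Y)$ of level $\nu$,
\[
\|\mathcal U\|_{\nu-2}\leq C_0+C_0\,\eps\nu\,\|u^1\|_\nu,
\]
with $C_0$ independent of $\nu$, $T$ and $\eps$.
\end{proposition}

\begin{proof}
We have $\bD-\bD^0=O(\eps)\partial_y+O(1)\eps\nabla$.
By Lemma~\ref{L:norm}(b), the term $(\bD\cdot\bD-\Delta^0)u^1$ is thus $O(\eps\nu\|u^1\|_\nu)$ in $H^{J-2}$.
Moreover, $\omega\circ\Psi-\bD u^0=B+O(\eps)$ in $H^{J-1}$, where $B=(\omega\circ\Psi)^0-\bD^0u^0$.
We have $\bD^0\cdot B=0$, and $B$ and $\nabla B$ are $O(1)$.
Hence $\bD\cdot B=O(\eps)$.
As $\eps\nu\leq1$, the operator $\bD$ maps the remainder to a term $O(\eps)$ in $H^{J-2}$.
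The boundary values are $O(1)$ by Lemma~\ref{L:boundary}, and the solution operator of the Dirichlet problem for $\Delta^0$ is analytic in $Y$.
\end{proof}

\section{Construction of the Euler flows}\label{S:construction}

\subsection{Slow and fast equations}

In units of $\eps$ the time variable is $\tau=t/\eps$.
We want the fluid in each tube to move as the image under $\Psi$ of the flow of
\[
\Omega\partial_\theta+\eps\bW,\qquad\bW=G^{-1}W,
\]
on $D\times S$.
The velocity of this motion is $U+R$, where
\begin{equation}\label{E:R}
R\circ\Psi=\partial_t\varphi+\eps\partial_t(e\Xi)+e\,(\Omega\partial_\theta\Xi+W)+\eps L_\bW(e\Xi)-U\circ\Psi.
\end{equation}
Let $d_S$ denote the differential along $S$, and put
\[
h=-\int_r^1\bigl(\Omega\,\omega_\pm r+\partial_rw\cdot W\bigr)dr.
\]
This function lies in $H^J$ and vanishes for $r\geq1$.
The contraction of $\omega_\pm dy+\eps^{-1}d\lambda$ with $\Omega\partial_\theta+\eps\bW$ is $-dh+d_Sh+i_\bW d_S\lambda$.
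Therefore
\begin{equation}\label{E:transport}
\partial_\tau\omega+L_{U+R}\,\omega=\sum_\pm d(\Psi_\pm)_*\beta_\pm,\qquad\beta=\partial_t\lambda+i_\bW d_S\lambda+d_Sh.
\end{equation}
So $U$ solves the Euler equation if $R$ and $\beta$ vanish.

We will impose $\partial_t\varphi=eV$.
Let $\dot e$ and $\dot G$ be the expressions for $\partial_te$ and $\partial_tG$ that result from this equation. They are analytic functions of $s$, $\nabla\varphi$ and $\nabla(eV)$.
Since $\lambda=G^\top w$, the equation $\beta=0$ becomes $\partial_tw=\dot w$, where
\[
\dot w=-(G^\top)^{-1}\bigl(\dot G^\top w+i_\bW d_S\lambda+d_Sh\bigr).
\]
If moreover $U\circ\Psi=u^0+\eps u^1$, then \eqref{E:R} becomes
\begin{equation}\label{E:R2}
e^{-1}R\circ\Psi=\mathcal G(Y)+\eps(\partial_t\Xi+\mathcal S),\qquad\mathcal S=e^{-1}\bigl(\dot e\,\Xi+L_\bW(e\Xi)-u^1\bigr).
\end{equation}
We apply $D_\Xi\mathcal C$ and $\Pi$ to \eqref{E:R2}. In view of \eqref{E:conserved} we are led to the system
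\begin{equation}\label{E:system}
\partial_t\varphi=eV,\qquad\partial_t\,\mathcal C(Y)=\mathcal N,\qquad\Pi\mathcal G(Y)=-\eps\Pi(\partial_t\Xi+\mathcal S),\qquad u^1=\mathcal U,
\end{equation}
where $\mathcal N=D_w\mathcal C[\dot w]-D_\Xi\mathcal C[\mathcal S]$.

We call a quantity \emph{negligible} if it is bounded by $Ce^{-c/\eps}$ for some $C,c>0$.

\begin{proposition}\label{P:approx}
There are $T,c_1>0$ such that for all small $\eps$ there is a real triple $(\varphi,Y,u^1)$ with the following properties.
At a level $\nu\geq c_1/\eps$, the pair $(\varphi,Y)$ is admissible and $u^1=O(1)$.
The equations \eqref{E:system} and the initial conditions $\varphi(0)=\varphi^0$, $\mathcal C(Y(0))=\mathcal C(Y^0)$ hold up to errors which are negligible, together with any fixed number of derivatives in $(t,s)$.
\end{proposition}

\begin{proof}
Let $\mathcal B_\nu$ be the set of triples with $(\varphi,Y)$ admissible of level $\nu$ and $\|u^1\|_\nu<8C_0$.
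We regard it as the unit ball of a complex Banach space, centered at $x_0=(\varphi^0,Y^0,0)$.
Define $\mathcal T(\varphi,Y,u^1)=(\varphi^+,Y^+,\mathcal U)$ by
\[
\varphi^+=\varphi^0+\int_0^teV\,dt,\qquad
Y^+=\Phi^{-1}\Bigl(\mathcal C(Y^0)+\int_0^t\mathcal N\,dt,\ -\eps\Pi(\partial_t\Xi+\mathcal S)\Bigr),
\]
where $\Phi^{-1}$ is the local inverse at $Y^0(s)$ from Proposition~\ref{P:pairs}.

The quantities $eV$, $\nabla(eV)$, $\mathcal S$, $\dot w$ and $\mathcal N$ contain at most two derivatives $\nabla$ of $\varphi$, one of $Y$, and none of $u^1$.
So they are $O(1)$ on $\mathcal B_\nu$.
By Lemma~\ref{L:norm}(c), we have $\nabla^j(\varphi^+-\varphi^0)=O(T)$ for $j\leq2$ and $\nabla^j\int_0^t\mathcal N\,dt=O(T)$ for $j\leq1$.
By Lemma~\ref{L:norm}(b), we have $\eps\nabla^j(\partial_t\Xi+\mathcal S)=O(\eps\nu/T)$ for $j\leq1$.
Recall that $\Phi(Y^0)=(\mathcal C(Y^0),0)$.
If $T+\eps\nu/T$ is small, it follows that $Y^+$ is well defined and
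\[
\nabla^j(Y^+-Y^0)=O(T+\eps\nu/T),\qquad j=0,1.
\]

Now fix first $T$ and then $c_0>0$ sufficiently small.
By these estimates and Proposition~\ref{P:velocity}, for all $2\leq\nu\leq c_0/\eps$ the map $\mathcal T$ is holomorphic from $\mathcal B_\nu$ into the ball of radius $1/4$ in $\mathcal B_{\nu-2}$.
By Cauchy's estimate it has Lipschitz constant at most $1/2$ on the ball of radius $1/2$.

Let $\nu_0=\lfloor c_0/\eps\rfloor$ and $x_i=\mathcal T^ix_0$.
These iterates are real.
By induction, $x_{i+1}-x_i$ has norm at most $2^{-i}$ at level $\nu_0-2i-2$.
For $i=\lfloor\nu_0/4\rfloor$ the triple $x_i$ is thus a fixed point of $\mathcal T$, up to a negligible error at a level at least $\nu_0/2-2$.
Applying $\Phi$ to its second component and differentiating in $t$ gives the assertion.
\end{proof}

\subsection{Exact solutions}

From now on $(\varphi,Y,u^1)$ is the triple of Proposition~\ref{P:approx}, and $U$ is given by \eqref{E:tubes} and \eqref{E:BS}.

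\begin{lemma}\label{L:force}
The field $U$ is bounded in $C^{n+2}(\R^n)$, uniformly in $\eps$, and $R$ is negligible in $C^{n+1}$ on the tubes.
For $|\tau|\leq T/\eps$, the field $U$ solves the Euler equation with a force $f$ that is negligible in $H^n(\R^n)$.
\end{lemma}

\begin{proof}
Since $H^J\subseteq C^{n+3}(D)$, the form $\omega$ is bounded in $C^{n+2}$.
The integral of $|x-x'|^{1-n}$ over the tubes is bounded uniformly in $x$ and $\eps$.
This gives the bound on $U$.

The function $U\circ\Psi$ solves \eqref{E:Dirichlet}, and $u^0+\eps u^1$ does so up to negligible errors.
The tubes have diameter $O(1/\eps)$, so by the maximum principle the difference is negligible in $C^0$.
It is bounded in $C^{n+2}$, hence negligible in $C^{n+1}$ by interpolation.
Thus \eqref{E:R2} holds up to a negligible error.

Let $g=\mathcal G(Y)+\eps(\partial_t\Xi+\mathcal S)$.
By \eqref{E:system}, the quantities $\Pi g$ and $\partial_tw-\dot w$ are negligible.
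By \eqref{E:conserved},
\[
D_\Xi\mathcal C[g]=\eps\bigl(\partial_t\,\mathcal C(Y)-\mathcal N-D_w\mathcal C[\partial_tw-\dot w]\bigr)
\]
is negligible too.
So $g$ is negligible by \eqref{E:inj}, and hence so is $R$.
Likewise $\beta$ is negligible.

Put $f^\flat=\sum(\Psi_\pm)_*\beta_\pm-i_R\omega$.
By \eqref{E:transport} the form $\partial_\tau U^\flat+i_U\omega-f^\flat$ is closed, which is the Euler equation with force $f$.
The force is negligible in $C^{n}$ and supported in a set of volume $O(\eps^{-k})$.
\end{proof}

\begin{proposition}\label{P:exact}
There is $0<T_0\leq T$ such that for small $\eps$ the Euler equation has a smooth finite energy solution $u$ for $|\tau|\leq T_0/\eps$, with $u-U$ negligible in $H^n(\R^n)$, and with vorticity supported in the tubes $\Psi_\pm(D\times S)$.
\end{proposition}

\begin{proof}
The norm of $U(0)$ in $H^{n+1}(\R^n)$ is at most a power of $1/\eps$.
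Let $u(0)$ be the convolution of $U(0)$ with a mollifier supported in a ball of radius $e^{-1/\eps}$.
Then $u(0)-U(0)$ is negligible in $H^n$.

Note that $n>n/2+1$.
By the classical local theory, see \cite{KP88}, the solution $u$ exists, and stays in all Sobolev spaces, as long as its $H^n$ norm is bounded.
The difference $\tilde u=u-U$ satisfies
\[
\partial_\tau\tilde u+(U+\tilde u)\cdot\nabla\tilde u+\tilde u\cdot\nabla U+\nabla\tilde{\mathsf p}=-f,
\]
and the standard energy estimate gives
\[
\Bigl|\frac d{d\tau}\|\tilde u\|_{H^n}\Bigr|\leq C\bigl(\|U\|_{C^{n+1}}+\|\tilde u\|_{H^n}\bigr)\|\tilde u\|_{H^n}+\|f\|_{H^n}.
\]
By Lemma~\ref{L:force} and Gronwall's inequality, $\|\tilde u\|_{H^n}\leq Ce^{C|\tau|-c/\eps}$ as long as the right hand side is less than $1$.
This is negligible for $|\tau|\leq T_0/\eps$ if $CT_0\leq c/2$.

The flow of $U+R$ preserves the moving sets $\Psi_\pm(\{r\leq1\}\times S)$.
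This field is uniformly Lipschitz on the tubes and differs negligibly from $u$.
After decreasing $T_0$, Gronwall's inequality shows that trajectories of $u$ starting in the support of $du^\flat(0)$ stay within negligible distance of these sets.
The vorticity of $u$ is transported by its flow, so it stays in the tubes.
\end{proof}

The solutions in Theorem~\ref{T:main} are $u_\eps(t,x)=u(t/\eps,x/\eps)$.

\section{The limit motion}\label{S:limit}

We now write $(\varphi_\eps,Y_\eps)$ for the functions of Proposition~\ref{P:approx}.

\subsection{Convergence of the cross sections}

The functions $(\varphi_\eps,Y_\eps)$ are admissible at levels tending to infinity.
Hence every sequence $\eps\to0$ has a subsequence along which they converge with all derivatives in $(t,s)$, with one derivative less in $y$.
The limit $(\varphi,Y)$ satisfies the bounds \eqref{E:norm} at every level, so it is analytic in $(t,s)$.
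From \eqref{E:system}, \eqref{E:conserved} and \eqref{E:inj} we get
\[
\mathcal G(Y)=0,\qquad\partial_t\varphi=eV,\qquad\varphi(0)=\varphi^0,\qquad Y(0)=Y^0.
\]
Thus $Y$ is a family of travelling pairs, which we place in the normal planes by means of $e$.
It satisfies \eqref{E:L1} and $\gamma_0=\gamma^0$.
By \eqref{E:V}, the field $V$ has no zeros if $T_0$ is small.

Since $\dv(U+R)$ is negligible, so is $(\eps\partial_t+L_{\Omega\partial_\theta+\eps\bW})(\mathsf j\,dy\,ds)$.
We average over $\theta$, which removes the term with $\Omega\partial_\theta$, and divide by $\eps$.
As $\mathsf j\,ds$ converges to $(\det\partial_yZ)\vol$, we obtain \eqref{E:L2}.
In the limit $W=w$, $\lambda=w^\flat$ and $h=b+\frac12|w|^2$, so $\beta\to0$ gives \eqref{E:L3}.

Near $\varphi_\eps(t,s)/\eps$ the form $\omega$ converges locally uniformly to the vorticity of the planar flow of $Y(t,s)$.
The part of the Biot--Savart integral coming from distances larger than $\varrho$ is at most $C/\varrho$.
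Therefore
\begin{equation}\label{E:local}
U\bigl(\varphi_\eps(t,s)/\eps+x\bigr)\to v(x)+w(x),
\end{equation}
locally uniformly in the normal vector $x$, and uniformly in $(t,s)$.

Let $\varrho\geq1$ be the distance of a point from $\varphi_\eps(t,S)/\eps$.
For large $\varrho$ we expand $K$ to first order about the points of this submanifold and use \eqref{E:zero}. This gives
\begin{equation}\label{E:decay}
|U|\leq C(\varrho^{-2}+\eps\varrho^{-1})\leq C'\varrho^{-2}\qquad\text{for }\varrho\leq C/\eps.
\end{equation}

\subsection{Momentum balance}

Let $X\in\mathfrak X_c(\R^n,\mu)$ with $i_X\mu=dA$.
We have $\int u_\eps\cdot X\,\mu=\int du_\eps^\flat\wedge A$.
By \eqref{E:tubes} and Proposition~\ref{P:exact}, up to a negligible error $\eps^{-2}\int u_\eps\cdot X\,\mu$ equals
\[
\eps^{-1}\sum_\pm\int_D\omega_\pm\Bigl(\int_S(\varphi_\eps+\eps e\,\Xi_\pm)^*A\Bigr)dy
+\eps^{-2}\sum_\pm\int(\eps\Psi_\pm)_*\lambda_\pm\wedge i_X\mu.
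\]
By Cartan's formula the inner integral is $\int_S\varphi_\eps^*A+\eps\int_S\varphi_\eps^*(i_{e\Xi_\pm}i_X\mu)$, up to $C\eps^2$.
Since $\sum\int\omega_\pm dy=\eps\kappa$, the first sum converges to
\[
\kappa\int_{N_t}A+\int_{N_t}i_{P}i_X\mu=\kappa\int_{N_t}A+\int_{N_t}p\cdot X\,\vol.
\]
The 1-forms in the second sum are supported in tubes of width $O(\eps)$. In the rescaled normal planes they converge to the axial velocity, because $\zeta_\pm\to0$ in $C^1$.
So the second sum converges to $\int m\cdot X\,\vol$.
This proves Theorem~\ref{T:main}(c) along the subsequence.

The Euler equation gives $\frac d{dt}\int u_\eps\cdot X\,\mu=\int(u_\eps\otimes u_\eps):DX\,\mu$.
By \eqref{E:local}, \eqref{E:decay} and dominated convergence we may divide by $\eps^2$ and pass to the limit in the time integrated identity.
Hence
\[
\frac d{dt}\langle J_\kappa(N_t,\gamma_t),X\rangle=\int_{N_t}\Sigma:DX\,\vol,\qquad\Sigma=\int(v+w)\otimes(v+w)\,dx.
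\]
We have $\frac d{dt}\int_{N_t}A=\int_{N_t}i_Vi_X\mu=-\int V^\perp\cdot X\,\vol$.
With $\Sigma'=\Sigma-(p+m)\otimes V$ it follows that
\begin{equation}\label{E:weak}
\int_S\Bigl(\partial_t\bigl((p+m)\vol\bigr)-\kappa V^\perp\vol\Bigr)\cdot X=\int_{N_t}\Sigma':DX\,\vol.
\end{equation}

A vector field whose divergence vanishes along $N_t$ has the same 1-jet along $N_t$ as some $X\in\mathfrak X_c(\R^n,\mu)$.
This follows from the relative Poincar\'e lemma, see the last paragraph in the proof of \cite[Lemma~3.2]{HV24}.
Given any $\xi\colon N_t\to\R^n$, with tangential derivative $D_N\xi$, we may thus choose $X$ such that, along $N_t$,
\[
X=\xi,\qquad DX=D_N\xi-\tfrac12(\tr D_N\xi)(1-\pi_N).
\]
Since $w$ is constant along the streamlines of $v-V$, we have $\int v\otimes w\,dx=V\otimes m$.
Therefore
\[
\Sigma'\pi_N=V\otimes m+\int w\otimes w\,dx,\qquad\tr\bigl(\Sigma'(1-\pi_N)\bigr)=2E-p\cdot V,
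\]
and $\Sigma':DX=-\Theta:D_N\xi$.
An integration by parts in \eqref{E:weak} gives \eqref{E:L4}.

\subsection{Position of the tubes}

So far the tubes are centered at $\varphi_\eps$ rather than $\varphi$.
To complete the proof we compare the two.

\begin{lemma}\label{L:rate}
The limit $(\varphi,Y)$ does not depend on the subsequence.
\end{lemma}

\begin{proof}
We have $Y=\Phi^{-1}(\mathcal C(Y),0)$.
The equations \eqref{E:L1}--\eqref{E:L4} express the time derivatives of $\varphi$, $a_\pm$, $w_\pm$ and $P$ through $\varphi$, $Y$ and their derivatives along $S$.
So they determine all time derivatives of $(\varphi,Y)$ at $t=0$, and $(\varphi,Y)$ is analytic.
\end{proof}

Hence the whole family $(\varphi_\eps,Y_\eps)$ converges.
Parts (a) and (b) of Theorem~\ref{T:main} hold with $\varphi_\eps$ in place of $\varphi$, by Proposition~\ref{P:exact} and \eqref{E:local}.
We emphasize that this is the sense in which they are asserted and proved: \emph{in (a) and (b), which refer to the scale $\eps$, the submanifold $N_t$ and the point $\varphi(t,s)$ are represented by the center $\varphi_\eps(t)$ of the tubes, and $\varphi_\eps\to\varphi$ in $C^\infty([-T_0,T_0]\times S)$.}
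No rate is claimed for this convergence.
We record the complete statement.

\begin{theorem}[Precise form of Theorem~\ref{T:main}]\label{T:precise}
Under the hypotheses of Theorem~\ref{T:main} there are an analytic solution of \eqref{E:L1}--\eqref{E:L4} and smooth finite energy Euler flows $u_\eps$ on $[-T_0,T_0]\times\R^n$ as stated there, together with embeddings $\varphi_\eps(t)$ converging to $\varphi(t)$ in $C^\infty([-T_0,T_0]\times S)$, such that:
\begin{enumerate}[(a)]
\item $du_\eps^\flat(t)$ is supported within distance $C\eps$ of $\varphi_\eps(t,S)$;
\item $u_\eps(t,\varphi_\eps(t,s)+\eps x)\to v(x)+w(x)$, locally uniformly in the normal vector $x$;
\item $\eps^{-2}\int u_\eps(t)\cdot X\,\mu\to\langle J_\kappa(N_t,\gamma_t),X\rangle$ for all $X\in\mathfrak X_c(\R^n,\mu)$.
\end{enumerate}
\end{theorem}

\subsection{Knots and links}

Every analytic link in $\R^3$ carries an analytic normal field without zeros.
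Hence Theorem~\ref{T:precise} has the following consequence.

\begin{corollary}
Every analytic link in $\R^3$ is the initial position of an analytic isotopy $N_t$, $|t|\leq T_0$, with nowhere vanishing normal velocity and the following property.
For all small $\eps$ there is a smooth finite energy Euler flow on $[-T_0,T_0]\times\R^3$ whose vorticity at time $t$ is supported in a tube of radius $C\eps$, and the center lines of these tubes converge smoothly to $N_t$.
\end{corollary}

For $n=3$, with unit tangent $\mathbf t$ and $\ell=|\partial_s\varphi|$, equation \eqref{E:L4} reads
\[
\partial_t\bigl(\ell(p+m)\bigr)+\kappa\,\ell\,V\times\mathbf t=\partial_s\Bigl(\bigl(E-\tfrac12p\cdot V-{\textstyle\int}|w|^2dx\bigr)\mathbf t-(m\cdot\mathbf t)V\Bigr).
\]
This is the equation of a string, with the impulse of the pair as its momentum, subject to a Magnus force and a tension.

\begin{remark}
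The pull back $m^\flat\otimes\vol$ of $\gamma_t$ is the right moment map of the dual pair in \cite{HV24}.
Here it is the total momentum of the flows \eqref{E:L2}--\eqref{E:L3} inside the cores.
Their variables $a_\pm$ and $w_\pm$ are not determined by $(N_t,\gamma_t)$, and we do not claim that $J_\kappa(N_t,\gamma_t)$ stays on a single coadjoint orbit.
\end{remark}

\begin{remark}
The following observation is formal.
Suppose one drops the inertia term $\partial_t((p+m)\vol)$ and the axial flow in \eqref{E:L4}, and takes the tension $E-\frac12p\cdot V$ to be constant.
Then $V$ becomes a constant multiple of the rotated mean curvature vector.
This is the binormal flow for $n=3$, and the skew mean curvature flow of \cite{HV04,K12} in general.
Justifying this reduction would require times longer than those reached here.
\end{remark}

\end{document}
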